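\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\co}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Symb}{\mathrm{Symb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\iso}{\cong}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{BigTheorem}{Theorem}
\newtheorem{BigCor}[BigTheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Hyp}{Hypothesis}
\theoremstyle{remark}
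\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\theBigTheorem}{\Alph{BigTheorem}}

\begin{document}

\title{Degrees of points on Shimura curves of prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime not dividing the discriminant $\Delta>1$ of an indefinite rational quaternion algebra. We prove that every non-CM point of the Shimura curve $X_0^\Delta(p^N)$ has degree at least a constant multiple of $p^{N/2}$. It follows that the $p$-primary torsion of abelian surfaces with quaternionic multiplication by a given maximal order is bounded by a polynomial in the degree of the ground field. The proof interpolates the $p$-adic logarithms of Heegner points over a completed Hecke algebra, and uses them to construct a correspondence of bounded degree which annihilates a suitable part of the Mordell--Weil group.
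\end{abstract}

\maketitle

\section{Introduction}

Fix an indefinite quaternion division algebra over $\Q$, of discriminant $\Delta$, a maximal order $\co$ in it, and a prime $p$. Let $X_0^\Delta(p^N)$ be the Shimura curve over $\Q$ which classifies abelian surfaces with an action of $\co$, together with a cyclic $\co$-submodule of order $p^{2N}$. The \emph{degree} of a point $x\in X_0^\Delta(p^N)(\overline\Q)$ is $[\Q(x):\Q]$.

\begin{Hyp}
The prime $p$ is odd and does not divide $\Delta$. (This is relaxed in \S\ref{S:heegner} and \S\ref{ss:weight}, where $p$ is any prime.)
\end{Hyp}

Our main result is the following.

\begin{BigTheorem}\label{main}
There is a constant $C=C(\Delta,p)$ such that, for all $N$ and $d$, if $X_0^\Delta(p^N)$ has a non-CM point of degree $d$ then
$$
p^N\le C d^2.
$$
\end{BigTheorem}

\begin{BigCor}\label{torsion}
There is a constant $C=C(\Delta,p)$ such that every abelian surface $\mathcal A$ over a number field $F$ with $\mathrm{End}(\mathcal A_{\overline F})\iso\co$ satisfies
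$$
\#\mathcal A(F)[p^\infty]\le C\,[F:\Q]^4 .
$$
\end{BigCor}

Statements of this kind go back to Manin's theorem \cite{manin} on the $p$-primary torsion of elliptic curves over a fixed number field. The work of Cadoret and Tamagawa \cite{CT} implies that $N$ is bounded by some function of $\Delta$, $p$ and $d$. It gives no information about the function, because it rests on Faltings' theorem. In the same way, the results of Frey \cite{frey} and Abramovich \cite{abramovich} give a linear bound outside of a finite set of points, but that set depends on $d$ and is not controlled. For torsion, reduction modulo a small prime gives a bound exponential in the degree; see Clark and Xarles \cite{CX}. We know of no earlier polynomial bound for these surfaces. The analogous polynomial bound for the torsion of elliptic curves is Conjecture 1.2 of \cite{CP}. The method of Merel \cite{merel} and Parent \cite{parent} for elliptic curves works near a cusp, and $X_0^\Delta(p^N)$ has none.

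We do not expect the exponent in Theorem \ref{main} to be sharp. Lifting a fixed point up the tower shows only that it cannot be less than $1$. We do not treat $p=2$ or $p\mid\Delta$, and we have not made the constants explicit.

In \S\ref{S:heegner} we construct elements $\cL_D$ of a completed Hecke algebra whose values at weight two newforms, of arbitrarily large level at $p$, are the $p$-adic logarithms of Heegner points. In \S\ref{ss:weight} we show that these elements have few common zeros. The argument moves between weight two and higher weight, and is applied in turn at each prime dividing $\Delta$ before being applied at $p$. In \S\ref{ss:type} we deduce that, among the weight two newforms of root number $+1$ with a given principal series type at $p$, boundedly many have vanishing central value. These exceptional forms are then annihilated by a correspondence whose degree does not depend on the level. In \S\ref{S:points} we apply this correspondence to a point of small degree and obtain a rational function of impossibly small degree.

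We remark on the sources of these ideas. Heegner points were interpolated over the ordinary Hecke algebra by Howard \cite{howard}, and the logarithms of the resulting classes were studied by Castella \cite{castella}. We work with logarithms only, over the Hecke algebra of Emerton's completed cohomology \cite{emerton}. Our formula for them is a variant of that of Bertolini, Darmon and Prasanna \cite{BDP}. Proposition \ref{heegner values}(c) is in the spirit of Gross, Kohnen and Zagier \cite{GKZ}. The induction by change of prime is modeled on Khare and Wintenberger \cite{KW}, and its first step is a recent theorem of Jin \cite{jin}. Hecke fields of bounded degree over cyclotomic fields were studied by Hida \cite{hida}. The use of Hecke operators to produce principal divisors which violate a gonality bound appears in Derickx, Kamienny, Stein and Stoll \cite{DKSS}.

All newforms in this article are cuspidal and have trivial character.

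%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Heegner elements}\label{S:heegner}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $p$ is any prime and $M$ is a squarefree integer prime to $p$. Fix an isomorphism $\C\iso\overline\Q_p$. We extend scalars to this field without comment when decomposing into eigenspaces.

\subsection{Iwasawa modules}

Set $G=\PGL_2(\Z_p)$ and $\Lambda=\Z_p[[G]]$. Let $G_n\subset G$ be the image of the kernel of $\SL_2(\Z_p)\to\SL_2(\Z/p^n\Z)$. For odd $p$ this is the kernel of reduction modulo $p^n$. The group $G_2$ is uniform, so $\Lambda_0=\Z_p[[G_2]]$ is a Noetherian domain \cite{DDMS}, and $\Lambda$ is free of finite rank over it. \emph{Torsion} means $\Lambda_0$-torsion. A \emph{representation} is a continuous representation of $G$ on a finite dimensional $\Q_p$-vector space. We will use
$$
R_n=\Q_p[G/G_n],\qquad W_j=\Sym^{2j}(\Q_p^2)\otimes{\det}^{-j},\qquad W_j'=W_j\otimes\Q_p[\mathbb P^1(\F_p)].
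$$

The first estimate below is due to Harris \cite{harris}. The second is an averaged form of results of Marshall \cite{marshall} and Fu \cite{fu}.

\begin{Lem}\label{kernel}
For each nonzero $\mu\in\Lambda_0$,
$$
\dim\ker(\mu|R_n)=O(p^{2n}),\qquad \sum_{j\le J}\dim\ker(\mu|W_j)=O(J).
$$
\end{Lem}

\begin{proof}
After scaling, $\mu$ is nonzero modulo $p$. The graded ring of $\F_p[[G_2]]$ for the powers of the augmentation ideal is $\F_p[X_1,X_2,X_3]$. That of $\F_p[G_2/G_n]$ is its quotient by the $p^{n-2}$-th powers of the variables. Multiplication by the leading form of $\mu$ on this quotient has cokernel of dimension $O(p^{2n})$. This proves the first estimate.

For the second, view $G_2$ as a subgroup of $1+p^2M_2(\Z_p)$, and identify the latter set with $M_2(\Z_p)$. Then $1+p^2x$ acts by $y\mapsto x+y+p^2xy$. Let $\mathfrak a$ be the augmentation ideal of the completed $\F_p$-group algebra of the additive group $M_2(\Z_p)$. A linear automorphism congruent to $1$ modulo $p^2$ acts trivially on $\mathfrak a^i/\mathfrak a^{i+2}$. Hence $\mu$ acts on the graded ring $\F_p[X_1,\dots,X_4]$ as multiplication by its leading form, and its cokernel on the quotient by $\mathfrak a^{J+1}$ has dimension $O(J^3)$.

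By Mahler's theorem this quotient is dual to the reduction of the lattice of $\Z_p$-valued polynomials of degree at most $J$. So $\mu$ has kernel of dimension $O(J^3)$ on the dual of the space of such polynomials. That space contains $\Sym^a$ with multiplicity $(a+1)(\lfloor (J-a)/2\rfloor+1)$ for $a\le J$. The kernels of $\mu$ on the $\Sym^a$ with $J/4\le a\le J/2$ therefore have total dimension $O(J)$. Now sum over dyadic ranges.
\end{proof}

\begin{Lem}\label{rank}
\begin{enumerate}
\item If $\cQ$ is a finitely generated torsion right $\Lambda$-module, there are nonzero $\mu_1,\dots,\mu_s\in\Lambda_0$ such that $\dim(\cQ\otimes_\Lambda W)\le\sum_i\dim\ker(\mu_i|W)$ for all representations $W$.
\item If $\lambda\in\Lambda$ is nonzero, there are a nonzero $\mu\in\Lambda_0$ and an integer $s$ such that $\mathrm{rank}(\mu|W)\le s\cdot\mathrm{rank}(\lambda|W)$ for all representations $W$.
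\end{enumerate}
\end{Lem}

\begin{proof}
For (a), choose generators of $\cQ$ over $\Lambda_0$, and let $\mu_i$ annihilate the $i$-th one.

For (b), note that $G$ has no nontrivial finite normal subgroup. By \cite[Theorem A]{AB} the ring $\F_p[[G]]$ is prime, and hence so is $\Lambda$. By Goldie's theorem the ideal $\Lambda\lambda\Lambda$ contains a regular element $y$. Right multiplication by $y$ is injective on $\Lambda$, so $\Lambda/\Lambda y$ is torsion. Thus $\Lambda\lambda\Lambda$ contains a nonzero $\mu\in\Lambda_0$. Writing $\mu=\sum_{i\le s}a_i\lambda b_i$ gives the claim.
\end{proof}

\subsection{Modular symbols}\label{ss:symbols}

Let $\Gamma\subset\PGL_2(\Z)$ be the subgroup of matrices which are upper triangular modulo $M$. For a left $\Lambda$-module $W$ define
$$
\Symb(W)=\Hom_\Gamma(\mathrm{Div}^0(\mathbb P^1(\Q)),W).
$$
Hecke operators $T_m$, for $p\nmid m$, act functorially in $W$. For a prime $q\mid M$ the operator $T_q$ is the one often called $U_q$.

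We recall the Eichler--Shimura description of these spaces. As $\Gamma$ contains $\mathrm{diag}(-1,1)$, only one of the two signs appears.
\begin{itemize}
\item The space $\Symb(W_j)$ is the sum of an Eisenstein part of bounded dimension and a copy of $S_k(\Gamma_0(M))$, where $k=2j+2$. The operator $T_m$ acts on a newform $f$ by $a_m(f)/m^j$.
\item The same holds for $\Symb(W_j')$, with $\Gamma_0(Mp)$ in place of $\Gamma_0(M)$.
\item The cuspidal part of $\Symb(R_n)$ is a sum over weight two newforms $g$ of level dividing $Mp^\infty$. If $M$ divides the level of $g$, the $g$-part is the space of $G_n$-invariants in the local component $\pi_{g,p}$.
\end{itemize}
The operators $T_m$ with $(m,Mp)=1$ act semisimply on these spaces.

Define
$$
\cH=\Symb(\Lambda)=\varprojlim\Symb(\Z_p[G/G_n]).
$$
As $\mathrm{Div}^0(\mathbb P^1(\Q))$ is finitely generated over $\Gamma$, this is a right submodule of some $\Lambda^r$. So it is finitely generated and torsion-free. Let $\T$ be the inverse limit of the $\Z_p$-algebras generated by the $T_m$ acting on $\Symb(R_n)$. It acts continuously and $\Lambda$-linearly on $\cH$. For $x\in\cH$ and $v\in W$ there is an evident symbol $xv\in\Symb(W)$.

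\begin{Lem}\label{control}
For every representation $W$, the map $\cH\otimes_\Lambda W\to\Symb(W)$ is surjective.
\end{Lem}

\begin{proof}
It suffices to prove this with $\Gamma$ replaced by its intersection $\Gamma^+$ with $\mathrm{PSL}_2(\Z)$. Let $\sigma$ and $\tau$ be the standard generators of $\mathrm{PSL}_2(\Z)$, of orders $2$ and $3$. Let $V$ be the module induced from the $\Gamma^+$-module $W$. By Manin's relations the space of symbols is $(1-\sigma)V\cap(1-\tau)V$. This is the kernel of
$$
(1-\sigma)V\oplus(1-\tau)V\to V,
$$
and the cokernel of this map is the space of $\Gamma^+$-coinvariants of $W$.

The displayed complex is obtained by tensoring with $W$ the analogous complex for $\Lambda[1/p]$, whose terms are projective. The cokernel of the map in the lemma is therefore
$$
\mathrm{Tor}_1^{\Lambda[1/p]}\big(\Lambda[1/p]_{\Gamma^+},W\big)=H_1(\overline{\Gamma^+},W).
$$
The closure $\overline{\Gamma^+}$ is open in $G$. By Lazard's comparison theorem \cite{lazard} this group is a quotient of $H_1(\mathfrak{sl}_2,W)$, which vanishes by Whitehead's lemma.
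\end{proof}

It follows that $\T$ acts on every $\Symb(W)$. If $f$ is a newform of level $Mp^m$ which occurs there, we write $t(f)$ for the eigenvalue of $t\in\T$ on $f$.

\begin{Lem}\label{epsilon}
Let $f$ be a newform of weight greater than $2$ and level $M$ or $Mp$. There is an $\varepsilon\in\T$ with $\varepsilon(f)\ne0$ such that, for every $n$, the space $\varepsilon\cdot\Symb(R_n)$ is contained in the sum of the $g$-parts for newforms $g$ of level divisible by $Mp^2$.
\end{Lem}

\begin{proof}
Let $\T^0\subset\T$ be the closed subalgebra generated by the $T_r$ for primes $r\nmid Mp$. By the Chebotarev theorem there is a continuous function $\tr:\Gal(\overline\Q/\Q)\to\T^0$ taking the Frobenius of $r$ to $T_r$. Extend it linearly to the group ring. At $f$ it specializes to the trace of an absolutely irreducible representation, which is ramified at every prime dividing $M$ \cite{carayol}. Hence we may choose each of the following elements of $\T^0$ to be nonzero at $f$:
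\begin{itemize}
\item an element $\tr((\sigma_1\sigma_2-\sigma_2\sigma_1)\sigma_3)$, which vanishes on Eisenstein series;
\item for each prime $q\mid M$, an element $\tr((\sigma_1-1)\sigma_2)$ with $\sigma_1$ in an inertia group at $q$, which vanishes on newforms of level prime to $q$;
\item an element vanishing on the finitely many weight two newforms of level dividing $Mp$.
\end{itemize}
Let $\varepsilon$ be their product.
\end{proof}

Let $A\subset G$ be the diagonal torus. Let $e$ be $1$ or a positive fundamental discriminant, with character $\chi_e$, and assume that $\chi_e(q)=1$ for all primes $q\mid Mp$. For $\phi\in\Symb(W)$ define an element of the coinvariants $W_A$ by
$$
Z_e(\phi)=\sum_{a\bmod e}\chi_e(a)\,\alpha_a^{-1}\phi\big((a/e)-(\infty)\big),\qquad \alpha_a=\begin{pmatrix}1&a/e\\0&1\end{pmatrix}\in G.
$$
For $x\in\cH$ we regard $Z_e(x)$ as an element of
$$
\Z_p[[A\backslash G]]=\varprojlim\Z_p[A\backslash G/G_n].
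$$
Then $Z_e(xv)=Z_e(x)v$ in $W_A$.

\begin{Lem}\label{birch}
Let $f$ be a newform of weight $k$ and level $Mp^m$ occurring in $\Symb(W)$, where $W$ is $R_n$, $W_j$ or $W_j'$. There is a linear map $y$ from the $f$-part to $W_A\otimes\C$, independent of $e$, such that
$$
Z_e(\phi)=\sqrt e\,L(f\otimes\chi_e,k/2)\,y(\phi).
$$
If $W$ is $W_j$ or $W_j'$ then $y\ne0$.
\end{Lem}

\begin{proof}
This is Birch's formula. Each coordinate of $Z_e(\phi)$ is a Mellin transform, at the central point, of twisted Fourier series attached to translates of $f$ under $\PGL_2(\Q_p)$. After averaging over $A$, the coefficient of index $p^iu$ with $p\nmid u$ has the form $c_ia_u(f)$. The sum over $a$ multiplies this coefficient by $\sqrt e\,\chi_e(p^iu)=\sqrt e\,\chi_e(u)$. So the Mellin transform is $\sqrt e\,L(f\otimes\chi_e,k/2)$ times a local factor at $p$ which does not involve $e$.

For the symbol attached to the newform itself, the local factor is nonzero. Finally $Z_e$ is invariant under $\mathrm{diag}(-1,1)$, so nothing is lost in passing from $\Gamma^+$ to $\Gamma$.
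\end{proof}

\subsection{Interpolation of logarithms}

\begin{Def}
A negative fundamental discriminant $D$ is \emph{admissible} if it is odd, $D<-4$, and all primes dividing $Mp$ split in $\Q(\sqrt D)$. A pair $(D,e)$ is \emph{admissible} if $D$ is, and $e$ is as in \S\ref{ss:symbols} and prime to $2D$.
\end{Def}

Let $(D,e)$ be admissible. Put $K=\Q(\sqrt{De})$, let $H$ be its Hilbert class field, and let $\psi$ be the genus character attached to $(D,e)$. Let $\mathfrak p$ be the prime of $K$ determined by $\C\iso\overline\Q_p$, and fix an ideal $\mathfrak m$ of norm $M$. Let $h\in X_0(Mp^m)(H)$ be the Heegner point given by $\C/\co_K$ with its $\mathfrak m\mathfrak p^m$-torsion. Set
$$
y_{D,e}=\sum_{\sigma\in\Gal(H/K)}\psi(\sigma)\big([h^\sigma]-[\infty]\big)\in J_0(Mp^m)(H).
$$
For a weight two newform $g$ of level $Mp^m$, let $J_g$ be the associated quotient of $J_0(Mp^m)$. Let $\log_g$ be the $p$-adic logarithm attached to the differential $\omega_g=g\,dq/q$.

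\begin{Prop}\label{interpolation}
There is an $\cL_{D,e}\in\T$ such that $\cL_{D,e}(g)=\log_g(y_{D,e})$ for all weight two newforms $g$ of level $Mp^m$ with $m\ge2$.
\end{Prop}

\begin{proof}
These newforms have $a_p(g)=0$. Let $\T_n'$ be the quotient of $\T$ which acts faithfully on those of them occurring in $\Symb(R_n)$. It is free of finite rank over $\Z_p$.

For $\lambda\in\Hom(\T_n',\Z_p)$, the series $\sum_{p\nmid u}\lambda(T_u)q^u$ is a linear combination of these newforms with coefficients in $\Z_p$. By the theory of Serre and Katz \cite{serre,katz} it is a $p$-adic modular form of weight two and level $\Gamma_0(M)$, and
$$
F_\lambda=\sum_{p\nmid u}\frac{\lambda(T_u)}{u}q^u
$$
is a $p$-adic modular function over $\Z_p$. That is, $F_\lambda$ is an integral function on the ordinary locus of $X_0(M)$.

The images of the $h^\sigma$ in $X_0(M)$ are ordinary and do not depend on $m$. They are defined over an unramified extension of $\Q_p$, they are permuted by the Frobenius of $\mathfrak p$, and $\psi(\mathfrak p)=1$. Thus
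$$
\lambda\mapsto\sum_\sigma\psi(\sigma)F_\lambda(h^\sigma)
$$
takes values in $\Z_p$, and so is an element of $\T_n'$. These elements are compatible as $n$ varies. By compactness they come from some $\cL_{D,e}\in\T$.

Put $F_g=\sum a_u(g)q^u/u$. The level structure of $h^\sigma$ at $p$ is the canonical subgroup. It therefore suffices to show that
$$
\log_g([x]-[\infty])=F_g(x)
$$
for every ordinary point $x$ with canonical level structure at $p$. On each residue disc both sides are analytic primitives of $\omega_g$, so their difference depends only on the reduction of $x$. The correspondence $U_p$ takes $x$ to $p$ points of the same kind. They all reduce to the inverse Frobenius of the reduction of $x$. Each side sums to zero over these $p$ points, because $a_p(g)=0$ and $U_p[\infty]=p[\infty]$. Hence the difference vanishes on every disc.
\end{proof}

We abbreviate $\cL_D=\cL_{D,1}$. We will use three results about a newform $g$ of weight two, and one about newforms of any weight.
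\begin{itemize}
\item The Gross--Zagier formula \cite{GZ}. If $g$ has level $Mp^m$ and root number $+1$, then
\begin{equation}\label{GZ}
L(g\otimes\chi_e,1)\,L'(g\otimes\chi_D,1)=c_g\,|De|^{-1/2}\,\hat h(y^g_{D,e}).
\end{equation}
Here $y^g_{D,e}$ is the $g$-component of $y_{D,e}$, the height $\hat h$ is the absolute N\'eron--Tate height, and $c_g>0$ depends only on $g$.
\item The theorem of Kolyvagin and Logachev \cite{KL}. If $L(g,s)$ vanishes to order $r\le1$ at $s=1$, then $J_g(\Q)$ has rank $r$ over the Hecke field.
\item The $p$-adic analytic subgroup theorem \cite[Theorem 2.2]{FP}. If the logarithm of a nontorsion algebraic point of an abelian variety is killed by an algebraic differential $\omega$, then the point lies in an algebraic subgroup on which $\omega$ vanishes.
\item The theorem of Friedberg and Hoffstein \cite{FH}. Among the quadratic twists of a newform with prescribed local characters at finitely many places, infinitely many have nonzero central value if some have root number $+1$. Infinitely many have nonzero central derivative if some have root number $-1$.
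\end{itemize}

\begin{Prop}\label{heegner values}
Let $g$ be a weight two newform of level $Mp^m$ with $m\ge2$.
\begin{enumerate}
\item If $g$ has root number $+1$ and $L(g,1)=0$, then $\cL_D(g)=0$ for all admissible $D$.
\item If $L(g,1)\ne0$, then $\cL_D(g)\ne0$ for some admissible $D$.
\item For every admissible pair $(D,e)$,
$$
\cL_D(g)^2\sqrt e\,L(g\otimes\chi_e,1)=\cL_{D,e}(g)^2L(g,1).
$$
\end{enumerate}
\end{Prop}

\begin{proof}
Part (a) is immediate from (\ref{GZ}).

For (b), choose an admissible $D$ with $L'(g\otimes\chi_D,1)\ne0$. By (\ref{GZ}) the image $y$ of $y_{D,1}$ in $J_g(\Q(\sqrt D))$ has infinite order. As $J_g(\Q)$ is finite, $y$ is conjugate to $-y$ up to torsion. The identity component of the Zariski closure of $\Z y$ is therefore defined over $\Q$. It equals $J_g$, since $J_g$ is simple over $\Q$. The analytic subgroup theorem now gives $\log_g(y)\ne0$. This application of that theorem is the one made in \cite{BSW}.

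In (c), if $g$ has root number $-1$ then so does $g\otimes\chi_e$, and both sides vanish. Suppose the root number is $+1$. If $L'(g\otimes\chi_D,1)=0$, then $y^g_{D,1}=y^g_{D,e}=0$, and again both sides vanish.

Otherwise the $\chi_D$-eigenspace of the $g$-part of the Mordell--Weil group is a line. Let $v$ be a generator defined over the Hecke field. The point $y^g_{D,e}$ lies in the sum of the $\chi_D$- and $\chi_e$-eigenspaces. If $L(g\otimes\chi_e,1)=0$ the point is zero, and if not the $\chi_e$-eigenspace is zero. So $y^g_{D,e}=bv$ for a real algebraic number $b$, and similarly $y^g_{D,1}=av$. Comparing the two instances of (\ref{GZ}) gives
$$
a^2\sqrt e\,L(g\otimes\chi_e,1)=b^2L(g,1).
$$
Now multiply by $\log_g(v)^2$.
\end{proof}

\begin{Prop}\label{higher weight}
Let $f$ be a newform of weight $k>2$, level $M$ or $Mp$, and root number $+1$. If $L(f,k/2)=0$, then $\cL_D(f)=0$ for all admissible $D$.
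\end{Prop}

\begin{proof}
Take $\varepsilon$ as in Lemma \ref{epsilon}, and let $(D,e)$ be admissible. By Lemma \ref{birch} and Proposition \ref{heegner values}(c), the identity
\begin{equation}\label{symbol identity}
Z_e(\cL_D^2\,\varepsilon\phi)=Z_1(\cL_{D,e}^2\,\varepsilon\phi)
\end{equation}
holds for all $\phi\in\Symb(R_n)$ and all $n$. It therefore holds for all $\phi\in\cH$. By Lemma \ref{control} it holds for all $\phi$ in $\Symb(W_j)$ or $\Symb(W_j')$.

Take $\phi$ in the $f$-part with $y(\phi)\ne0$. Then (\ref{symbol identity}) becomes
$$
\cL_D(f)^2\sqrt e\,L(f\otimes\chi_e,k/2)=\cL_{D,e}(f)^2L(f,k/2)=0.
$$
By the theorem of Friedberg and Hoffstein we may choose $e$ so that $L(f\otimes\chi_e,k/2)\ne0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nonvanishing}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Call a newform \emph{exceptional} if its root number is $+1$ and its central $L$-value vanishes. By a theorem of Shimura \cite{shimura}, the set of exceptional newforms is stable under $\mathrm{Aut}(\C)$.

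\subsection{Changing the prime}\label{ss:weight}

Keep the notation of \S\ref{S:heegner}, so that $p$ is any prime not dividing $M$. Let $V(M)$ be the assertion that there are $O(k)$ exceptional newforms of level $M$ and weight at most $k$. This assertion does not involve $p$.

\begin{Prop}\label{cotorsion}
Assume $V(M)$. There are admissible $D_1,\dots,D_s$ such that
$$
\cQ=\cH\Big/\Big(\sum_i\cL_{D_i}\cH+\sum_{q\mid M}(T_q^2-1)\cH\Big)
$$
is a torsion module.
\end{Prop}

\begin{proof}
Let $\cN\subset\cH$ be the common kernel of all the $\cL_D$ and all the $T_q^2-1$. We first show that $\cN=0$. If not, replace $\cN$ by a nonzero simultaneous eigenspace for the $T_q$ with $q\mid M$.

Let $\lambda$ be a nonzero coordinate of an element of $\cN\subset\Lambda^r$. The image $\cN W_j$ of $\cN\otimes W_j$ in $\Symb(W_j)$ has dimension at least $\mathrm{rank}(\lambda|W_j)$. By Lemmas \ref{kernel} and \ref{rank}(b), the sum of these dimensions over the $j\le J$ of either parity is $\gg J^2$.

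The space $\cN W_j$ is Hecke stable. It contains no cusp forms which are old at a prime $q\mid M$, because the eigenvalues of $T_q$ on such forms have absolute value $\sqrt q$. Apart from a part of bounded dimension it is therefore spanned by newforms of level $M$. Their root number is determined by the eigenvalues of the $T_q$ and the parity of $j$. Choose the parity which gives $+1$. By $V(M)$, some $\cN W_j$ with $j>0$ contains a newform $f$ with nonzero central value.

Take $\varepsilon$ as in Lemma \ref{epsilon}. By Lemma \ref{birch}, $Z_1$ is nonzero on $\varepsilon\cN W_j$. Hence $Z_1(x)\ne0$ for some $x\in\varepsilon\cN$, and the same holds for the image of $x$ in some $\Symb(R_n)$. By Lemma \ref{birch} again, this image has a nonzero component at a weight two newform $g$ of level divisible by $Mp^2$ with $L(g,1)\ne0$. But $\cL_Dx=0$ for all $D$, and so $\cL_D(g)=0$ for all $D$. This contradicts Proposition \ref{heegner values}(b). Thus $\cN=0$.

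Now tensor $\cH$ with the skew field of fractions of $\Lambda_0$. We obtain a finite dimensional vector space on which our operators commute and have no common kernel. Finitely many of them already have no common kernel. By Fitting's lemma their images span the space.
\end{proof}

\begin{Thm}\label{V}
The assertion $V(M)$ holds for every squarefree $M$. In particular, the conclusion of Proposition \ref{cotorsion} holds for every squarefree $M$ and every prime $p\nmid M$.
\end{Thm}

\begin{proof}
Jin \cite{jin} has proved that there are no exceptional newforms of level one. So it suffices to show that $V(M)$ implies $V(Mp)$ for any prime $p\nmid M$.

Let $f$ be exceptional of level $Mp$ and weight $2j+2>2$. The operators $T_q^2-1$ vanish at $f$, and so do the $\cL_{D_i}$ by Proposition \ref{higher weight}. By Lemma \ref{control} the number of such $f$ is at most $\dim(\cQ\otimes_\Lambda W_j')$. As a representation of $G_2$, the space $W_j'$ is a sum of $p+1$ copies of $W_j$. By Lemmas \ref{kernel} and \ref{rank}(a), the sum of these dimensions over $j\le J$ is $O(J)$.
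\end{proof}

\begin{Rem}
The case of level one also follows from Proposition \ref{higher weight}, with $M=1$, $p=2$ and $D=-7$. By a theorem of Tate \cite{tate}, all eigenvalues of the $T_r$ for odd primes $r$ vanish in characteristic $2$. So $\T$ is local, and every $F_g$ reduces to $\sum_{u\ \mathrm{odd}}q^{u^2}$, which is $1/j$ modulo $2$. The $j$-invariant of discriminant $-7$ is $-3375$, which is odd. Hence $\cL_{-7}$ is a unit.
\end{Rem}

\subsection{Exceptional forms of a given type}\label{ss:type}

From now on $p$ is odd and $M=\Delta$. For $n\ge2$, let $B_n\subset G$ be the subgroup of matrices which are upper triangular modulo $p^n$. It maps onto $(\Z/p^n\Z)^\times$ by the ratio of the diagonal entries. For a primitive character $\chi$ modulo $p^n$, put $\sigma_\chi=\mathrm{Ind}_{B_n}^G\chi$.

We recall some facts from \cite{casselman}. The representation $\sigma_\chi$ is irreducible of dimension $p^{n-1}(p+1)$, and $\sigma_\chi\iso\sigma_{\chi'}$ exactly when $\chi'=\chi^{\pm1}$. A local component $\pi_{g,p}$ contains $\sigma_\chi$ exactly when it is a principal series whose inducing characters restrict to $\chi$ and $\chi^{-1}$ on $\Z_p^\times$. Its conductor is then $p^{2n}$. We say that $g$ has \emph{type} $\chi$ if it has weight two and level $\Delta p^{2n}$, and $\pi_{g,p}$ contains $\sigma_\chi$.

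\begin{Thm}\label{bounded}
The number of exceptional newforms of type $\chi$ is bounded independently of $n$ and $\chi$.
\end{Thm}

\begin{proof}
Let $b$ be this number. It is the same for all Galois conjugates of $\chi$. There are at least $\varphi(p^{n-1})$ conjugates, and so there are at least $b\,\varphi(p^{n-1})/2$ exceptional newforms whose type is conjugate to $\chi$.

By Proposition \ref{heegner values}(a), the operators defining $\cQ$ vanish on each of these newforms. By Lemma \ref{control}, each contributes at least $\dim\sigma_\chi>p^n$ to the dimension of $\cQ\otimes_\Lambda R_n$. This dimension is $O(p^{2n})$, by Theorem \ref{V} and Lemmas \ref{kernel} and \ref{rank}(a). Hence $b=O(1)$.
\end{proof}

Fix a prime $\ell\nmid2\Delta$ with $\ell\equiv1\pmod p$. The \emph{length} of a polynomial over $\Z[(\Z/p^n\Z)^\times]$ is the sum of the absolute values of all of its integer coefficients.

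\begin{Cor}\label{annihilator}
For each $n\ge2$ there is a monic polynomial $P_n\in\Z[(\Z/p^n\Z)^\times][X]$, of degree and length bounded independently of $n$, such that
$$
\chi(P_n)(a_\ell(g))=0
$$
for every primitive $\chi$ modulo $p^n$ and every exceptional $g$ of type $\chi$.
\end{Cor}

\begin{proof}
Fix $\chi$, and consider $\prod(X-a_\ell(g))$, the product being over the exceptional $g$ of type $\chi$. This polynomial has bounded degree, and its coefficients lie in $\Z[\chi]$. All of their conjugates are bounded, as $|a_\ell(g)|\le2\sqrt\ell$.

We now use an argument of Cassels \cite{cassels}. We have $\Z[\chi]=\Z[\mu_{rp^{n-1}}]$ for some $r\mid p-1$. Let $\zeta$ be a root of unity of order $p^{n-1}$. The powers $\zeta^i$ with $0\le i<p^{n-2}$ form a basis of $\Z[\chi]$ over $\Z[\mu_{rp}]$. The mean of $|\sum c_i\zeta^i|^2$ over all complex embeddings is the sum of the means of the $|c_i|^2$. So an element of $\Z[\chi]$ with bounded conjugates has boundedly many nonzero $c_i$, and these lie in a fixed finite set. Such an element is a sum of boundedly many terms $\pm\chi(u)$.

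Our polynomial therefore lifts to a monic polynomial over the group ring, of bounded length. The lift has the required property for $\chi$ and for all of its conjugates. There are at most $p-1$ conjugacy classes of primitive characters. Let $P_n$ be the product of one such lift for each class.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Points of small degree}\label{S:points}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section all implied constants depend only on $\Delta$ and $p$.

\subsection{Shimura curves}

Fix an isomorphism $\co\otimes\Z_p\iso M_2(\Z_p)$. For an open subgroup $H\subset G$, let $X_H$ be the Shimura curve over $\Q$ whose level is the preimage of $H$ at $p$ and is maximal elsewhere. Write $X=X_G$.

The stabilizer in the quaternion algebra of a non-CM point of the upper half plane is the center. This has two consequences. First, $G/G_n$ acts simply transitively on the fiber of $X_{G_n}\to X$ over a non-CM point. Second, for each prime $r\nmid\Delta$ the Hecke correspondence at $r$ makes the non-CM points of $X$ into a disjoint union of $(r+1)$-regular trees.

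A non-CM point of $X_0^\Delta(p^N)$ is the same as an oriented path of length $N$, without backtracking, in one of the trees at $p$. Recording the midpoint of the path identifies $X_0^\Delta(p^{2n})$ with $X_{AG_n}$. The map $X_{AG_n}\to X_{AG_{n-1}}$ removes the two ends of the path. Let $w$ be the full Atkin--Lehner involution of $X_{AG_n}$. It reverses the path and applies the involution $w_\Delta$, and so it commutes with these maps.

Let $Y_n=X_{H_n}$, where $H_n$ is the kernel of $B_n\to(\Z/p^n\Z)^\times$. The group $(\Z/p^n\Z)^\times$ acts on $Y_n$ by automorphisms $\langle u\rangle$ defined over $\Q$. By the Jacobian of $X_H$ we mean the variety of divisor classes having degree zero on every geometric component. We use the following facts.
\begin{enumerate}
\item By the Jacquet--Langlands correspondence, \cite{carayol} and Faltings' isogeny theorem, the Jacobian of $X_H$ is isogenous over $\Q$ to a product of varieties $J_g$. Here $g$ runs over the weight two newforms of level $\Delta p^m$ with $\pi_{g,p}^H\ne0$. This decomposition is compatible with the Hecke operators and with the action of the normalizer of $H$.
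\item If $g$ has level $\Delta p^{2n}$, then $w$ acts on the $g$-part of the Jacobian of $X_{AG_n}$ as the negative of the root number. Indeed this holds on the modular curve, and passing to the Shimura curve changes one sign for each of the even number of primes dividing $\Delta$.
\item The operator $T_\ell-\ell-1$ kills the rational torsion of the Jacobian of $Y_n$. This follows from the Eichler--Shimura relation, since rational torsion injects into the reduction at $\ell$.
\item Every nonconstant function on a geometric component of $Y_n$ has degree $\gg p^{2n}$. There are two components, each of hyperbolic area $\gg p^{2n}$, and by Abramovich's theorem \cite{abramovich} the gonality of a congruence Shimura curve is at least a constant multiple of its area.
\end{enumerate}

\begin{Lem}\label{tree}
A monic polynomial in $T_\ell$ with coefficients in $\Z[(\Z/p^n\Z)^\times]$ acts injectively on the divisors of $Y_n$ which are supported on non-CM points.
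\end{Lem}

\begin{proof}
Let the polynomial have degree $m$, and let $E$ be a nonzero divisor. Choose one of the trees at $\ell$ which meets the image of the support of $E$ in $X$, and choose a root in it. Let $y$ be a point of the support above a vertex of this tree at maximal distance from the root.

Follow the correspondence $T_\ell$ from $y$ for $m$ steps directed away from the root, arriving at a point $y'$. The operators $\langle u\rangle$ do not change the image of a point in $X$. So only the term $T_\ell^m$ can reach $y'$ from the support of $E$, and it does so only from $y$, along one path. The coefficient of $y'$ in the image of $E$ therefore equals the coefficient of $y$ in $E$.
\end{proof}

\subsection{A principal divisor}

The \emph{mass} of a divisor is the sum of the absolute values of its coefficients.

\begin{Prop}\label{key}
Suppose $n\ge2$. Let $x\in X_{AG_n}(\overline\Q)$ be a non-CM point with image $\bar x$ in $X_{AG_{n-1}}$. Assume that $\Q(x)=\Q(\bar x)$, and that $w\bar x$ is not a Galois conjugate of $\bar x$. Then $[\Q(x):\Q]\gg p^n$.
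\end{Prop}

\begin{proof}
Put $d=[\Q(x):\Q]$, and let $D_0$ be the sum of the conjugates of $x$. Let $\widetilde D$ be the pullback of $D_0-wD_0$ to $X_{G_n}$. It is rational over $\Q$ and has mass $2d\varphi(p^n)$. It has degree zero on every geometric component, because $X_{AG_n}$ is geometrically connected.

We first claim that the representation of $G$ generated by the divisor $\widetilde D$ contains some $\sigma_\chi$ with $\chi$ primitive modulo $p^n$. By our two assumptions, $x$ is the only point above $\bar x$ in the support of $D_0-wD_0$. Choose a point $\tilde x$ of $X_{G_n}$ above $x$, and use it to identify the $G_{n-1}$-orbit of $\tilde x$ with
$$
G_{n-1}/G_n\iso M_2(\F_p)/\F_p.
$$
On this orbit $\widetilde D$ is the characteristic function of the diagonal subgroup.

The characters of $G_{n-1}/G_n$ are indexed by the matrices of trace zero over $\F_p$. The divisor $\widetilde D$ has a nonzero component at each character which is trivial on the diagonal. One of these is indexed by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, which is nonzero and diagonalizable over $\F_p$.

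The characters indexed by nonzero diagonalizable matrices account for a subspace of the regular representation of $G/G_n$ of dimension
$$
\tfrac12p(p^2-1)\cdot[G:G_{n-1}]=\tfrac12p^{3n-4}(p^2-1)^2.
$$
Each $\sigma_\chi$ restricts to a sum of such characters. The $\tfrac12p^{n-2}(p-1)^2$ distinct representations $\sigma_\chi$ already account for the same dimension. So they are the only irreducible representations of $G/G_n$ containing such a character, and the claim follows.

The representation $\sigma_\chi$ is irreducible and contains a vector on which $B_n$ acts through $\chi$. Hence some $G$-translate of $\widetilde D$ has a pushforward $E$ to $Y_n$ with a nonzero component at a primitive character of $(\Z/p^n\Z)^\times$. The divisor
$$
E'=\big(\langle1+p^{n-1}\rangle-1\big)E
$$
is then nonzero. It is rational over $\Q$, has mass $O(dp^n)$, and has degree zero on each geometric component.

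Consider the class of $E'$ in the Mordell--Weil group tensored with $\C$. It has components only at primitive characters $\chi$. By Frobenius reciprocity, the $\chi$-component involves only newforms $g$ of type $\chi$. There are three cases.
\begin{itemize}
\item If $g$ has root number $-1$, the $g$-component of $D_0-wD_0$ vanishes by (b). So does that of $E'$, which is its image under a Hecke equivariant homomorphism.
\item If $L(g,1)\ne0$, then $J_g(\Q)$ is finite, and the $g$-component vanishes.
\item If $g$ is exceptional, the $g$-component is killed by $P_n(T_\ell)$, by Corollary \ref{annihilator}.
\end{itemize}
Thus $P_n(T_\ell)E'$ is torsion, and by (c) the divisor
$$
(T_\ell-\ell-1)P_n(T_\ell)E'
$$
is principal. It is nonzero by Lemma \ref{tree}. Its mass is $O(dp^n)$, because $P_n$ has bounded degree and length. Some geometric component of $Y_n$ therefore carries a nonconstant function of degree $O(dp^n)$. By (d) we conclude that $p^{2n}\ll dp^n$.
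\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume $N\ge4$. A non-CM point of degree $d$ on $X_0^\Delta(p^N)$ is a path $v_0,\dots,v_N$ in one of the trees $\mathcal T$ at $p$.

The group $\Gal(\overline\Q/\Q)\times\langle w_\Delta\rangle$ acts on the union of these trees, with finite orbits. The stabilizer of $\mathcal T$ therefore fixes a point $o$, which is a vertex or the midpoint of an edge. There are real numbers $i_0$ and $c$ such that the distance from $v_i$ to $o$ is $|i-i_0|+c$. Choose
$$
i\in\{\lfloor N/2\rfloor,\ \lfloor N/2\rfloor+1\}\quad\text{with}\quad i\ne i_0,
$$
and put $n_1=\lfloor N/2\rfloor-1$. For $1\le n\le n_1$, let $x_n\in X_{AG_n}$ be the path $v_{i-n},\dots,v_{i+n}$, and let $d_n$ be its degree. Then $d_1\mid d_2\mid\dots\mid d_{n_1}\mid d$.

The point $wx_n$ is not conjugate to $x_n$. If it were, some element of the stabilizer of $\mathcal T$ would interchange $v_{i-n}$ and $v_{i+n}$. But these vertices are at different distances from $o$.

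Let $m$ be the largest integer with $2\le m\le n_1$ and $d_m=d_{m-1}$. If there is none, let $m=1$. By Proposition \ref{key} in the first case, and trivially in the second,
$$
d_m\gg p^m.
$$

For $m<n\le n_1$ we have $d_n/d_{n-1}>1$. The absolute Galois group of $\Q(v_i)$ acts on the fiber of the tower above $v_i$ through a closed subgroup of $G$, and the ratios $d_n/d_{n-1}$ are the successive indices in a chain of open subgroups of it. The prime-to-$p$ part of their product therefore divides $\#\PGL_2(\F_p)$. So all but boundedly many of these ratios are divisible by $p$, and
$$
d\ge d_{n_1}\gg p^{n_1-m}d_m\gg p^{n_1}\gg p^{N/2}.
$$
This proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{torsion}]
All endomorphisms of $\mathcal A$ are defined over $F'=F(\mathcal A[3])$ by \cite{silverberg}, and $[F':F]$ is bounded by an absolute constant. Over $F'$ the $p$-adic Tate module is $L\oplus L$ for a Galois module $L$ which is free of rank two over $\Z_p$. Write the Galois invariants of $L\otimes\Q_p/\Z_p$ as $\Z/p^a\Z\times\Z/p^b\Z$.

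The two cyclic factors are Galois stable and have trivial intersection. They define paths of lengths $a$ and $b$ leaving $\mathcal A$ in different directions. Together these give an $F'$-rational point of $X_0^\Delta(p^{a+b})$, which is not a CM point since $\mathrm{End}(\mathcal A_{\overline F})\iso\co$. By Theorem \ref{main} we have $p^{a+b}\ll[F:\Q]^2$, and so
$$
\#\mathcal A(F)[p^\infty]\le p^{2(a+b)}\ll[F:\Q]^4. \qedhere
$$
\end{proof}

\end{document}
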